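\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\YM}{\operatorname{YM}}
\newcommand{\wt}{\widetilde}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Yang--Mills energy, least area and the Schottky problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\sloppy

The Fourier transform turns a very positive line bundle on a subvariety of
an abelian variety into an almost flat bundle of large rank. We prove a
converse which needs no complex structure: on a flat torus, connections of
large rank and small enough curvature transform, in the limit, into
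integral cycles on the dual torus. This gives the asymptotics of the least
Yang--Mills energy, a variational solution of the Schottky problem, and an
analytic criterion for a class on an abelian variety to be algebraic.

\section{Statement of the theorems.}

\subsection{} Let $V$ be a Euclidean space and $\Lambda\subset V$ a
lattice of covolume $1$. Set $T=V/\Lambda$ and $T^\circ=V^*/\Lambda^*$.
Let $x_j$ be orthonormal coordinates on $V$ and $\xi_j$ the dual
coordinates on $V^*$. We identify
$$H^j(T,\Z)=\textstyle\bigwedge^j\Lambda^*=H_j(T^\circ,\Z).$$

A \emph{connection of rank $r$} is a unitary connection $\nabla$ on some
smooth Hermitian bundle $E$ of rank $r$ over $T$. Put
$$B=\frac{i}{2\pi}\nabla^2=\sum_{j<l}B_{jl}\,dx_j\wedge dx_l,\qquad
\YM(\nabla)=\int_T\sum_{j<l}\tr B_{jl}^2 .$$
For $\kappa\in H^2(T,\Z)$ let $\cE_r(\kappa)$ be the infimum of $\YM$ over
all connections of rank $r$ with $c_1(E)=\kappa$.

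An \emph{integral cycle} is a closed rectifiable current with integer
multiplicities (see \cite{F}). Let $M(\kappa)$ be the least area of an
integral $2$-cycle of class $\kappa$ in $T^\circ$. It is attained, by the
Federer--Fleming compactness theorem.

\subsection{Theorem.}\label{energy} For every flat torus $T$ as above and
every $\kappa\in H^2(T,\Z)$ one has
$$\lim_{r\to\infty}r\,\cE_r(\kappa)=M(\kappa)^2 .$$

\subsection{Corollary.}\label{schottky} Let $(J,\theta)$ be a complex
principally polarized abelian variety of dimension $g$, with the flat
K\"ahler metric of class $\theta$. Then
$$\lim_{r\to\infty}r\,\cE_r(\theta)\ge g^2,$$
and equality holds if and only if $(J,\theta)$ is a product of Jacobians
of smooth curves.

\subsection{}\label{def} The surface of least area can be read off from
the connections. For $v\in V$ let $P_v=\exp(\nabla_v)$. Thus $(P_vs)(x)$
is the parallel transport of $s(x+v)$ to $x$ along the segment. For
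$\lambda\in\Lambda$ the operator $P_\lambda$ is a unitary endomorphism of
$E$. For a smooth function
$a=\sum_\lambda a_\lambda e^{2\pi i\lambda\cdot\xi}$ on $T^\circ$ put
$a(\nabla)=\sum a_\lambda P_\lambda$.

Fix $k\ge1$. Define a distribution $\mu_\nabla$ and a $2k$-dimensional
current $Z_\nabla$ on $T^\circ$ by
$$\mu_\nabla(a)=\frac1r\int_T\tr a(\nabla),\qquad
Z_\nabla(a\,d\xi_I)=\frac1{k!}\int_T\tr\big(a(\nabla)(B^k)_I\big),$$
where $B^k=\sum_{|I|=2k}(B^k)_I\,dx_I$.

For an endomorphism $b$ of $E$ put
$\|b\|_q=(\frac1r\int_T\tr|b|^q)^{1/q}$; for $q=\infty$ this means the
supremum of the operator norm. The norm of a form is the largest norm of
its coefficients. We call a sequence of connections \emph{$k$-admissible}
if
$$r\to\infty\qquad\text{and}\qquad\|B\|_{k+1}=O(r^{-1/k}).$$
By H\"older's inequality this is the smallest order of magnitude
compatible with $\ch_k(E)\ne0$. For $k=1$ the bound says that $r\YM(\nabla)$
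is bounded. The index of the sequence will be omitted.

\subsection{Theorem.}\label{comp} (i) Every $k$-admissible sequence has a
subsequence along which $\mu_\nabla$ converges to a probability measure
$\mu$, the currents $Z_\nabla$ converge to an integral $2k$-cycle $Z$, and
$\ch_k(E)=[Z]$.

(ii) Suppose that $k=1$, $c_1(E)=\kappa$ and
$r\YM(\nabla)\to M(\kappa)^2$. Then $Z$ has least area in its class, and
its area measure is $M(\kappa)\mu$.

\subsection{Theorem.}\label{hodge} Let $T$ be a complex abelian variety
and $\kappa\in H^{2k}(T,\Z)$, where $1\le k\le\dim T$. The following are
equivalent.

(a) $\kappa$ is the class of an algebraic $k$-cycle on the dual variety
$T^\circ$, with integer coefficients.

(b) There is a sequence of Hermitian holomorphic bundles on $T$ with
$\ch_k=\kappa$, $r\to\infty$ and $\|B\|_\infty=O(r^{-1/k})$.

(c) There is a $k$-admissible sequence of connections with $\ch_k=\kappa$
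and $\|B^{0,2}\|_{k+1}=o(r^{-1/k})$.

\medskip\noindent
\emph{Remark.} The bundles in (c) need not carry any holomorphic
structure. So the Hodge conjecture for abelian varieties is equivalent to
the approximate solvability of $B^{0,2}=0$, in the sense of (c), for some
nonzero multiple of each Hodge class.

\section{Proof of the theorems.}

The passage from cycles to connections is given by the following fact,
which we prove in \ref{p0p}.

\subsection{Proposition.}\label{p0} Let $\Sigma$ be a compact connected
K\"ahler manifold of dimension $k$ whose K\"ahler form is a positive
multiple of the Chern form of a Hermitian holomorphic line bundle $L$. Let
$f:\Sigma\to T^\circ$ be a smooth map. For $d\gg0$ there are connections
on $T$ of rank $r=\chi(K_\Sigma\otimes L^d)$ with these properties.

(i) $\ch_k=f_*[\Sigma]$, $\ch_j=0$ for $j>k$, and $\|B\|_\infty=O(1/d)$.

(ii) If $T$ is complex and $f$ is holomorphic, then $B$ has type $(1,1)$.

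(iii) If $k=1$, $\deg L=1$ and $f$ is $1$-Lipschitz, then
$r\YM\le\operatorname{area}(\Sigma)^2+o(1)$.

\subsection{}\label{bracket} For the opposite passage fix a
$k$-admissible sequence and put
$$\hbar=r^{-1/k},\qquad p=k+1,\qquad m=2k+1 .$$
We write $\Tr$ for the trace of a matrix or of an operator on a Hilbert
space, and $\|A\|_q=(\frac1r\Tr|A|^q)^{1/q}$ for such $A$. The letter $c$
denotes constants that do not depend on the term of the sequence. Set
$$\langle A_0,\dots,A_{2k}\rangle=\frac{(-2\pi i)^k}{k!}
\sum_{\sigma\in S_{2k}}\sgn(\sigma)\,
\Tr\big(A_0A_{\sigma(1)}\cdots A_{\sigma(2k)}\big).$$
This bracket is alternating in all $2k+1$ arguments, since a cycle of odd
length is an even permutation. Grouping the factors in pairs, we see that
it is a linear combination of traces of $A_0$ times $k$ commutators.

Let $S$ be a compactly supported $2k$-cycle of finite mass in $\R^m$, with
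real coefficients, and let $w_j$ be the coordinates of $\R^m$. We call $S$
a \emph{matrix limit} if there are Hermitian matrices $X_1,\dots,X_m$ of
size $O(r)$ and of bounded operator norm such that
$\|[X_j,X_l]\|_p=O(\hbar)$ and
\begin{equation}\label{ml}
\langle a(X),X_{j_1},\dots,X_{j_{2k}}\rangle\longrightarrow
S(a\,dw_{j_1}\wedge\dots\wedge dw_{j_{2k}})
\end{equation}
for every noncommutative polynomial $a$.

\subsection{Proposition.}\label{p1} Along a subsequence, $\mu_\nabla$
converges to a probability measure $\mu$ and $Z_\nabla$ converges to a
cycle $Z$ of finite mass. Let $\wt Z$ be the periodic lift of $Z$ to
$V^*$. For every compactly supported smooth map $\phi:V^*\to\R^m$ the
cycle $\phi_*\wt Z$ is a matrix limit. If $k=1$, then for every $2$-form
$\alpha$
\begin{equation}\label{CS}
|Z(\alpha)|^2\le\liminf r\YM(\nabla)\cdot\int|\alpha|^2d\mu .
\end{equation}

Here $\phi_*\wt Z$ is well defined and closed because $\phi^*$ of a form
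of positive degree has compact support.

\subsection{Proposition.}\label{p2} Every matrix limit is an integral
cycle.

\medskip
These two propositions are proved in \ref{p1p} and \ref{p2p}. First we
deduce the theorems.

\subsection{}\emph{Proof of Theorem \ref{comp}(i).}
The periods $Z_\nabla(d\xi_I)$ are the coefficients of $\ch_k(E)$. They
converge and lie in a lattice, so eventually $\ch_k(E)=[Z]$. We must show
that $Z$ is integral.

Fix $I$ with $|I|=2k$ and an open ball $Q\subset V^*$. For almost every
$z\in\R^{2k}$ the slice $\nu_z$ of $\wt Z$ by the plane $\xi_I=z$ is a
signed Radon measure (\cite{F}, 4.3). Take $\phi$ whose first $2k$
components coincide with $\xi_I$ on $Q$, and whose last component is an
arbitrary real $f\in C_c^\infty(Q)$. Away from $w_m=0$, the slice of
$\phi_*\wt Z$ by the line over $z$ is $f_*(\nu_z|_Q)$. By \ref{p1} and
\ref{p2} this slice is an integer combination of points for almost every
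$z$. Hence $\nu_z(\{f>1\})\in\Z$.

Let $f$ run through a countable uniformly dense subset of
$C_c^\infty(Q)$. If $K\subset U\subset Q$ with $K$ compact and $U$ open,
one of the sets $\{f>1\}$ lies between $K$ and $U$. By regularity, for
almost every $z$ the measure $\nu_z$ takes integer values on all Borel
subsets of $Q$. So $\nu_z|_Q$ is a finite integer combination of points.

White's theorem \cite{W} says that a flat chain of finite mass in
Euclidean space is rectifiable if almost all its $0$-dimensional slices by
coordinate planes are rectifiable. Thus $\wt Z$ is rectifiable in $Q$. At
almost every point of $\wt Z$ some projection $\xi_I$ is nondegenerate on
the tangent plane, and there the multiplicity agrees up to sign with that
of the slice. So the multiplicities are integers.

\subsection{}\emph{Proof of Theorems \ref{energy} and \ref{comp}(ii).}
Recall that $M(\kappa)$ is also the infimum of the areas of smooth maps
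$f:\Sigma\to T^\circ$ of class $\kappa$, where $\Sigma$ is a closed
connected oriented surface. Indeed, one approximates a minimizer by a
$C^1$ image of a polyhedral cycle (\cite{F}, 4.2.20), glues the triangles
in pairs along their edges, joins the components by thin tubes, and
smooths the map.

Give $\Sigma$ the pulled-back metric plus a small multiple of a fixed
Riemannian metric. Then $f$ is $1$-Lipschitz and the area of $\Sigma$ is
as close to $M(\kappa)$ as we wish. The area form is proportional to the
Chern form of a line bundle of degree one. The ranks in \ref{p0}(iii) take
all large values, so $\limsup r\cE_r(\kappa)\le M(\kappa)^2$.

Conversely, take connections with $c_1=\kappa$, $r\to\infty$ and
$r\YM\to\ell^2$, where $0\le\ell<\infty$. Let $Z$ and $\mu$ be as in
\ref{comp}(i). By (\ref{CS}) we have $Z=\zeta\mu$ for a field of
$2$-vectors $\zeta$ with $\|\zeta\|_{L^2(\mu)}\le\ell$. Since $Z$ is an
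integral cycle of class $\kappa$,
$$M(\kappa)\le\operatorname{area}(Z)=\|\zeta\|_{L^1(\mu)}
\le\|\zeta\|_{L^2(\mu)}\le\ell .$$
This proves \ref{energy}. If $\ell=M(\kappa)$ then all these inequalities
are equalities, so $|\zeta|=M(\kappa)$ almost everywhere. This proves
\ref{comp}(ii).

\subsection{}\emph{Proof of Corollary \ref{schottky}.}
The volume of $J$ is $1$. The polarization is a holomorphic isometry
$J\to J^\circ$, and under it $\theta\in H^2(J,\Z)=H_2(J^\circ,\Z)$ becomes
the curve class $\theta^{g-1}/(g-1)!$, of degree $g$. By Wirtinger's
inequality $M(\theta)\ge g$. Equality holds exactly when the class
contains an integral cycle whose tangent planes are positively oriented
complex lines. By King's theorem \cite{Ki} such cycles are the effective
algebraic $1$-cycles. By the criterion of Matsusaka and Hoyt \cite{M},
\cite{Ho}, the class $\theta^{g-1}/(g-1)!$ is effective if and only if
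$(J,\theta)$ is a product of Jacobians. Now apply \ref{energy}.

\subsection{}\emph{Proof of Theorem \ref{hodge}.}
Clearly (b) implies (c).

Assume (c), and let $Z$ be as in \ref{comp}(i). Every term of $B^k$ that
is not of type $(k,k)$ contains $B^{0,2}$ or its adjoint. By H\"older's
inequality it contributes $o(1)$ to $Z_\nabla$. So $Z$ is an integral
cycle of bidimension $(k,k)$. By the theorem of Harvey--Shiffman and
Alexander \cite{HS}, \cite{A}, such a cycle is an integer combination of
complex subvarieties. These are algebraic by Chow's theorem, and (a)
follows.

Assume (a). Let $H$ be a very ample class on $T^\circ$, put $g=\dim T$,
and let $\gamma\in H_2(T^\circ)=H^2(T)$ be the curve class $H^{g-1}$. The
cup power $\gamma^k\in H^{2k}(T)=H_{2k}(T^\circ)$ is a positive rational
multiple of $H^{g-k}$. Every subvariety is a component of a complete
intersection of multiples of $H$. Therefore
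$\kappa=\sum[Z_j]-e\gamma^k$ for some subvarieties $Z_j$ and an integer
$e>0$.

Apply \ref{p0} to resolutions of the $Z_j$, and to a smooth curve of class
$\gamma$. The curve gives a bundle $E_1$ with
$\ch(E_1)=\operatorname{rk}E_1+\gamma$, so
$E_1^\vee\otimes E_1^{\otimes(k-1)}$ has $\ch_k=-\gamma^k$. Take the
direct sum of $e$ copies of this bundle and of the bundles attached to the
$Z_j$. It is holomorphic, it has $\ch_k=\kappa$, its rank is of order
$d^k$, and its curvature is $O(1/d)$. This is (b).

\subsection{}\label{calc} We turn to Proposition \ref{p1}. We regard the
operators $D_j=\frac1{2\pi i}\nabla_j$ on $L^2(T,E)$ as almost commuting
coordinates on $V^*$. They satisfy $[D_j,D_l]=\frac{i}{2\pi}B_{jl}$.

We have $P_vP_w=u_{v,w}P_{v+w}$, where the unitary endomorphism $u_{v,w}$
is the holonomy around a triangle. Contract the triangle to its vertex and
differentiate the holonomy. This expresses $u_{v,w}-1$ as the integral
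over the triangle of the curvature, multiplied on both sides by unitary
maps. Minkowski's inequality and the translation invariance of the measure
on $T$ give
\begin{equation}\label{tri}
\|u_{v,w}-1\|_p\le c\,|v|\,|w|\,\hbar .
\end{equation}

By a \emph{kernel} we mean an operator $K=\int_VK_vP_v\,dv$, where $K_v$
is a smooth family of endomorphisms of $E$, rapidly decreasing in $v$ with
all its derivatives. It is a smoothing operator, and
\begin{equation}\label{trace}
\Tr K=\sum_{\lambda\in\Lambda}\int_T\tr(K_\lambda P_\lambda).
\end{equation}
Let $0\le j\le p$. An endomorphism $b$ has \emph{order $j$} if
$\|b\|_{p/j}=O(\hbar^j)$. A kernel has order $j$ if
$\sup_v(1+|v|)^N\|K_v\|_{p/j}=O(\hbar^j)$ for every $N$. Conjugation by
$P_v$ preserves the norms of endomorphisms. So by H\"older's inequality
orders add under products, as long as the sum is at most $p$. By
(\ref{trace}), a kernel of order $j$ has trace
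$O(r\hbar^j)=O(\hbar^{j-k})$.

We also need the following comparison, valid for $2\le q\le\infty$:
\begin{equation}\label{schatten}
\|K\|_q\le\sup_v\sum_{\lambda\in\Lambda}\|K_{v+\lambda}\|_q .
\end{equation}
Indeed, the right side bounds the $L^q$-norm of the integral kernel of $K$
on $T\times T$. That norm bounds $\|K\|_q$ for $q=2$ and for $q=\infty$,
hence for all $q\ge2$ by interpolation.

Let $\cS$ be the Schwartz space of $V^*$. For
$f=\int\hat f(v)e^{2\pi iv\cdot\xi}dv$ in $\cS$ put
$\rho(f)=\int\hat f(v)P_v\,dv$. This is a kernel of order $0$, and it is
self-adjoint if $f$ is real. Extend $\rho$ linearly to the algebra
$\cS\oplus\C[\xi]$ by sending a monomial to the symmetrized product of the
corresponding $D_j$. Put
$$\omega(f,f')=\rho(ff')-\rho(f)\rho(f').$$
Let $\cL$ be the sum of $\cS$ and the space of affine functions.

\subsection{Lemma.}\label{order} For $f,f'\in\cL$ the operator
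$\omega(f,f')$ is the sum of a kernel and an endomorphism, both of order
$1$. The endomorphism is absent if $f$ or $f'$ lies in $\cS$.

\emph{Proof of the lemma.}
For $f,f'\in\cS$ we have
$$\omega(f,f')=\iint\hat f(v)\hat f'(w)(1-u_{v,w})P_{v+w}\,dv\,dw,$$
and (\ref{tri}) applies. Now differentiate the relation
$P_vP_w=u_{v,w}P_{v+w}$ at $v=0$, or at $w=0$. We find that $D_jP_v$ and
$P_vD_j$ both have the form $\frac1{2\pi i}\partial P_v/\partial v_j+b_vP_v$
with $\|b_v\|_p\le c|v|\hbar$. Integration by parts then handles
$\omega(\xi_j,f)$ and $\omega(f,\xi_j)$. Finally,
$\omega(\xi_j,\xi_l)=-\frac{i}{4\pi}B_{jl}$.

\medskip
Let $f_0,\dots,f_{2k}\in\cL$, with at least one of them in $\cS$. Moving
that one to the first place, we see that
$\langle\rho(f_0),\dots,\rho(f_{2k})\rangle$ is the trace of a kernel of
order $k$. So it is bounded, in terms of finitely many seminorms of the
$f_j$. Passing to a subsequence, we obtain a continuous alternating form
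$$\Phi(f_0,\dots,f_{2k})=\lim\,\langle\rho(f_0),\dots,\rho(f_{2k})\rangle.$$
It vanishes when one argument is constant.

\subsection{Lemma.}\label{leib} For $f,f'\in\cS$ and
$f_0,f_2,\dots,f_{2k}\in\cL$ one has
$$\Phi(f_0,ff',f_2,\dots)=\Phi(f_0f,f',f_2,\dots)+\Phi(f_0f',f,f_2,\dots).$$

\emph{Proof of the lemma.}
For $a_j\in\cS\oplus\C[\xi]$, at least one of them in $\cS$, put
$$\varphi(a_0,\dots,a_{2k})=
\Tr\big(\rho(a_0)\,\omega(a_1,a_2)\cdots\omega(a_{2k-1},a_{2k})\big).$$
Its antisymmetrization in $a_1,\dots,a_{2k}$ is a fixed nonzero multiple
of $\langle\rho(a_0),\dots,\rho(a_{2k})\rangle$. We have the identity
$$\omega(a_1a_2,a_3)-\omega(a_1,a_2a_3)
=\rho(a_1)\omega(a_2,a_3)-\omega(a_1,a_2)\rho(a_3).$$
It makes the Hochschild coboundary of $\varphi$ telescope:
\begin{align*}
b\varphi(a_0,\dots,a_{2k+1})={}&
\Tr\big(\omega(a_0,a_1)\cdots\omega(a_{2k},a_{2k+1})\big)\\
&-\Tr\big(\omega(a_{2k+1},a_0)\cdots\omega(a_{2k-1},a_{2k})\big).
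\end{align*}
If all $a_j$ lie in $\cL$, these are traces of kernels of order $k+1$, so
they tend to $0$.

In the Hochschild complex of a commutative algebra,
$$b(f_0\otimes f\otimes f')=f_0f\otimes f'-f_0\otimes ff'+f_0f'\otimes f,$$
and $b$ is a derivation of the shuffle product (\cite{Lo}, 4.2). Multiply
this relation by the cycles $1\otimes f_2,\dots,1\otimes f_{2k}$ and apply
$\varphi$. On the right we get the three antisymmetrizations that occur in
the lemma. On the left we get a signed sum of values of $b\varphi$ on
permutations of $f_0,f,f',f_2,\dots,f_{2k}$, which tends to $0$.

\subsection{}\label{p1p}\emph{Proof of Proposition \ref{p1}.}

(i) \emph{The limits.} Let $a,a'\in C^\infty(T^\circ)$. The endomorphism
$a(\nabla)$ has order $0$ and its adjoint is $\bar a(\nabla)$. By
(\ref{tri}), $(aa')(\nabla)-a(\nabla)a'(\nabla)$ has order $1$. So a
subsequence of $\mu_\nabla$ converges to a distribution $\mu$ with
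$\mu(1)=1$ and $\mu(|a|^2)\ge0$, that is, to a probability measure.
Moreover $\|a(\nabla)\|_q\to\|a\|_{L^q(\mu)}$ for every even integer $q$.

H\"older's inequality gives
$$|Z_\nabla(a\,d\xi_I)|\le c\,r\hbar^k\|a(\nabla)\|_p
\le c\,\|a(\nabla)\|_{2p}.$$
Hence a further subsequence of $Z_\nabla$ converges to a current $Z$ of
finite mass. For $k=1$ the Cauchy--Schwarz inequality gives
$$\Big|Z_\nabla\Big(\sum_{j<l}a_{jl}\,d\xi_j\wedge d\xi_l\Big)\Big|^2
\le r\YM(\nabla)\sum_{j<l}\|a_{jl}(\nabla)\|_2^2,$$
which implies (\ref{CS}).

(ii) \emph{The current $Z$ is closed.} For $I=(j_1,\dots,j_{2k})$ the
alternating sum of the products of $D_{j_1},\dots,D_{j_{2k}}$ is
$(i/2\pi)^k(B^k)_I$. So (\ref{trace}) and the Poisson formula give
$$\Phi(f,\xi_{j_1},\dots,\xi_{j_{2k}})=\wt Z(f\,d\xi_I).$$

Let $f_0$ have compact support, and let $f_1\in\cL$ vanish near this
support. Choose $\psi\in C_c^\infty$ with $f_0\psi=f_0$ and $f_1\psi=0$.
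By \ref{leib}, $\Phi(f_1,f_0\psi,\dots)=0$. Thus
$\Phi(f_0,\dots,f_{2k})$ depends only on the germs of $f_1,\dots,f_{2k}$
along the support of $f_0$. We claim that
\begin{equation}\label{form}
\Phi(f_0,\dots,f_{2k})=\wt Z(f_0\,df_1\wedge\dots\wedge df_{2k}).
\end{equation}
If the germs are polynomial, this follows by applying \ref{leib} to
products of cut-off coordinate functions. The general case follows by
continuity.

Now let all $f_j$ have compact support, and let $f_0=1$ near the support
of $f_1$. Then
$\wt Z(df_1\wedge\dots\wedge df_{2k})=-\Phi(f_1,f_0,f_2,\dots)=0$. So $Z$
is closed.

(iii) \emph{The matrices.} Choose a real $\chi\in C_c^\infty(V^*)$ with
$\chi\phi=\phi$. Let $\Pi$ be the spectral projector of $\rho(\chi)$ for
$[\frac12,\infty)$. Its rank is at most $4\Tr\rho(\chi)^2$, which is
$O(r)$ by (\ref{schatten}). By \ref{order} and (\ref{schatten}),
$$\|(1-\Pi)\rho(\phi_j)\|_p\le2\|(1-\rho(\chi))\rho(\phi_j)\|_p
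=2\|\omega(\chi,\phi_j)\|_p=O(\hbar).$$
Put $X_j=\Pi\rho(\phi_j)\Pi$. These are Hermitian matrices of size $O(r)$
and of bounded norm, and $\|X_j-\rho(\phi_j)\|_p=O(\hbar)$. It follows
that $\|[X_j,X_l]\|_p=O(\hbar)$. It also follows that
$\|a(X)-\rho(a\circ\phi)\|_p=O(\hbar)$ for every noncommutative polynomial
$a$ without constant term.

In the bracket in (\ref{ml}) replace $a(X)$ by $\rho(a\circ\phi)$ and
$X_j$ by $\rho(\phi_j)$, one argument at a time. At each step move the
difference to the first place. The error is then a sum of traces of
products of $k+1$ factors, each of which is $O(\hbar)$ in $\|\cdot\|_p$.
So it is $O(r\hbar^{k+1})=O(\hbar)$. Now (\ref{form}) gives (\ref{ml})
with $S=\phi_*\wt Z$. For $a=1$ both sides of (\ref{ml}) vanish.

\subsection{} We turn to Proposition \ref{p2}. Let $X_1,\dots,X_m$ be
Hermitian matrices. For $y\in\R^m$ and $t>0$ put
$$H=\sum_j(X_j-y_j)^2,\qquad R=(H+t)^{-1}.$$
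For a matrix function $Y$ of $y$ put
$\nn{Y}_q=(\frac1r\int_{\R^m}\Tr|Y|^q\,dy)^{1/q}$. These norms satisfy
H\"older's inequality.

\subsection{Lemma.}\label{res} Let $q\ge2$ and $s>m/2q$. For every matrix
$A$ independent of $y$ one has
$$\nn{R^sA}_q\le c\,t^{\frac m{2q}-s}\|A\|_q,$$
where $c$ depends only on $m$, $q$ and $s$.

\emph{Proof of the lemma.}
We first show that
\begin{equation}\label{dia}
\int e^{-\tau H}dy\le(\pi/\tau)^{m/2}
\end{equation}
as an inequality of matrices. By Trotter's formula, $e^{-\tau H}$ is the
limit of the products $(\prod_je^{-\tau(X_j-y_j)^2/N})^N$. Each factor is
the average of $e^{i\zeta(X_j-y_j)}$ over a real Gaussian variable
$\zeta$. So the whole product is an average of $e^{-i\zeta\cdot y}U$,
where $U$ is a random unitary matrix independent of $y$, and
$\zeta\in\R^m$ is a random vector for which $e^{-i\zeta\cdot y}$ has
average $e^{-\tau|y|^2}$. Integrate the product against
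$e^{-\epsilon|y|^2}$, whose Fourier transform is positive. The result has
norm at most $\int e^{-(\tau+\epsilon)|y|^2}dy$. Letting $N\to\infty$ and
then $\epsilon\to0$ we get (\ref{dia}).

Hence $\nn{e^{-\tau H}A}_q\le(\pi/2\tau)^{m/2q}\|A\|_q$ for $q=2$. This is
also true for $q=\infty$, and so for all $q\ge2$ by interpolation. It
remains to use the formula
$\Gamma(s)R^s=\int_0^\infty e^{-\tau(H+t)}\tau^{s-1}d\tau$.

\subsection{}\label{p2p}\emph{Proof of Proposition \ref{p2}.}
The cycle $S$ has codimension one, finite mass and compact support. So it
is the boundary of $u\cdot[\R^m]$ for a compactly supported function $u$
of bounded variation. It suffices to show that $u$ takes integer values,
since a boundary of finite mass of an integer rectifiable current is
integral (\cite{F}, 4.2.16). Put
$$\beta_y=\sum_j(-1)^{j-1}(w_j-y_j)\,
dw_1\wedge\dots\wedge\widehat{dw_j}\wedge\dots\wedge dw_m .$$
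By the solid angle formula, for almost every $y$
\begin{equation}\label{angle}
u(y)=\frac{\Gamma(m/2)}{2\pi^{m/2}}\,S\Big(\frac{\beta_y}{|w-y|^m}\Big).
\end{equation}

Choose anticommuting Hermitian involutions $\gamma_1,\dots,\gamma_m$ of
$\C^{2^k}$. Their product has trace $\pm(2i)^k$. A product of an odd
number of them, fewer than $m$, has trace $0$. Put
$$L=\sum_j(X_j-y_j)\otimes\gamma_j,\qquad
W=\sum_{j<l}[X_j,X_l]\otimes\gamma_j\gamma_l,\qquad G_t=(L^2+t)^{-1}.$$
Then $L^2=H+W$ and $\|W\|_p=O(\hbar)$. The matrix $L$ has even size and is
invertible for almost every $y$, so $\frac12\Tr\sgn L$ is an integer. We
will show that this function of $y$ converges to $\pm u$ in $L^1_{loc}$.

(i) \emph{Expansion of the resolvent.} Iterating $G_t=R-RWG_t$ we get
$$G_t=\sum_{j=0}^k(-RW)^jR+(-RW)^{k+1}G_t .$$
Multiply by $L$ and take the trace. The terms with $j<k$ contain too few
$\gamma$'s and vanish. So $\Tr(LG_t)=M_t+N_t$, where
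$$M_t=\Tr\big(L(-RW)^kR\big),\qquad N_t=\Tr\big(G_tL(-RW)^{k+1}\big).$$
Since $m<2p$, Lemma \ref{res} gives
$\nn{RW}_p\le c\hbar\,t^{m/2p-1}$. The operator norm of $G_tL$ is at most
$t^{-1/2}$. Therefore
\begin{equation}\label{N}
\|N_t\|_{L^1}\le c\,r\hbar^{k+1}t^{m/2-p-1/2}=c\,\hbar/t .
\end{equation}

To bound $M_t$ put $\sigma=1-\frac1{2m}$ and $s=\frac m{2p\sigma}$, so
that $\frac12<s<1$. Write
$$M_t=\pm\Tr\big(R^{1/2}\cdot R^{1/2}L\cdot(R^{1-s}\cdot R^sW)^k\big).$$
The operator norm of $R^{1/2}L$ is at most $m$, because
$(X_j-y_j)^2\le H$. The other factors have the form $R^aA$ with $A=1$ or
$A=W$. Apply \ref{res} to each of them with $q=m/(2a\sigma)$. This
exponent is at least $2$, and it equals $p$ when $A=W$. Also
$\|1\|_q\le c$, because the size of the matrices is $O(r)$. The numbers
$a$ add up to $m/2$. So the whole product has norm
$\nn{\cdot}_{1/\sigma}$ at most
$c\hbar^kt^{-m(1-\sigma)/2}=c\hbar^kt^{-1/4}$. Since
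$|\Tr Y|\le cr\|Y\|_{1/\sigma}$, we obtain the first of the bounds
\begin{equation}\label{M}
\|M_t\|_{L^{1/\sigma}}\le c\,t^{-1/4},\qquad|M_t(y)|\le c\,t^{-m/2}.
\end{equation}
The second follows from $R\le1/t$.

(ii) \emph{The signature.} For real $x$ we have
$$\frac1\pi\int_\hbar^\infty\frac x{x^2+t}\,\frac{dt}{\sqrt t}
=\frac2\pi\arctan\frac x{\sqrt\hbar}.$$
At infinity $\sgn x-\frac2\pi\arctan x$ expands in odd powers of $1/x$.
Solving a Vandermonde system, we find constants $c_1,\dots,c_p$ such that
$$\psi(x)=\sgn x-\frac2\pi\arctan x-\sum_{j=1}^p\frac{c_jx}{x^2+j}$$
satisfies $|\psi(x)|\le c(1+x^2)^{-p}$. Then
$$\Tr\sgn L=\frac1\pi\int_\hbar^\infty\Tr(LG_t)\frac{dt}{\sqrt t}
+\sqrt\hbar\sum_jc_j\Tr(LG_{j\hbar})+\Tr\psi(L/\sqrt\hbar).$$
By (\ref{N}) and (\ref{M}) the middle term is $O(\hbar^{1/4})$ in
$L^1_{loc}$. For the last term take $t=\hbar$ and note that
$$\nn{G_\hbar}_p\le\nn{R}_p+\hbar^{-1}\nn{RW}_p\le c\,\hbar^{m/2p-1}.$$
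So that term has $L^1$-norm at most
$cr\nn{\hbar G_\hbar}_p^p\le cr\hbar^{m/2}=c\sqrt\hbar$. By (\ref{N}) the
contribution of $N_t$ to the integral is also $O(\sqrt\hbar)$ in $L^1$.
Thus, in $L^1_{loc}$,
\begin{equation}\label{sig}
\tfrac12\Tr\sgn L=\frac1{2\pi}\int_\hbar^\infty M_t\,\frac{dt}{\sqrt t}+o(1).
\end{equation}

(iii) \emph{The limit of $M_t$.} Let $e_1,\dots,e_m$ generate an exterior
algebra. Put $\eta=\sum X_je_j$ and
$\Omega=\eta^2=\sum_{j<l}[X_j,X_l]e_je_l$. We claim that for polynomials
$a_1,\dots,a_k$ in the $X_j$
\begin{equation}\label{move}
\Tr(a_1\Omega\,a_2\Omega\cdots a_k\Omega)
=\Tr(a_1\cdots a_k\,\Omega^k)+O(\hbar).
\end{equation}
The difference is a sum of terms $\Tr([\Omega,a]Y)$, where $a$ is a
polynomial and $Y$ is a product of polynomials and of $k-1$ factors
$\Omega$. We have $[\Omega,a]=\eta[\eta,a]+[\eta,a]\eta$. Since $\eta$ and
$[\eta,a]Y$ are odd,
$$\Tr([\Omega,a]Y)=\Tr([\eta,a][\eta,Y]).$$
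Now $\eta$ commutes with $\Omega$. So every term on the right contains
$k+1$ factors that are $O(\hbar)$ in $\|\cdot\|_p$. This proves
(\ref{move}).

Fix $t$ and $y$. Taking the trace over $\C^{2^k}$, we see that $M_t(y)$ is
$\pm(2i)^k$ times the coefficient of $e_1\cdots e_m$ in
$$\sum_je_j\Tr\big(R(X_j-y_j)(R\Omega)^k\big).$$
The matrices $H$ are uniformly bounded, so we can approximate $R$ within
$\epsilon$ in operator norm by a fixed polynomial in $H$. This changes the
trace by at most $c\epsilon\,r\hbar^k=c\epsilon$. Hence (\ref{move}) and
(\ref{ml}) give
$$M_t(y)\longrightarrow\pm\frac{k!}{\pi^k}\,
S\Big(\frac{\beta_y}{(|w-y|^2+t)^{k+1}}\Big),$$
with a sign that depends only on $k$ and on the choice of the $\gamma_j$.

By (\ref{M}) we may pass to the limit in (\ref{sig}) by dominated
convergence. Since
$$\int_0^\infty\frac{t^{-1/2}\,dt}{(|w-y|^2+t)^{k+1}}
=\frac{\sqrt\pi\,\Gamma(m/2)}{k!\,|w-y|^m},$$
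the limit is, up to sign, the right side of (\ref{angle}). So $u$ is a
limit of integer-valued functions, and the proposition follows.

\subsection{}\label{p0p}\emph{Proof of Proposition \ref{p0}.}
A point $x\in V$ defines the flat connection $d+2\pi i\sum x_jd\xi_j$ on
$T^\circ$. Twisting $L^d$ by its pull-back we get the Dolbeault operator
$$\bar\partial_x=\bar\partial+\sum x_j\alpha_j,\qquad
\alpha_j=2\pi i\,(f^*d\xi_j)^{0,1}\wedge\ .$$
Let $\varpi$ be the K\"ahler form, and write the Chern form of $L^d$ as
$b\varpi/2\pi$. Thus $b$ is proportional to $d$. On $(k,q)$-forms the
Bochner--Kodaira identity reads $\Box=\Box'+qb$, where $\Box$ is the
Laplacian of $\bar\partial_x$ and $\Box'\ge0$ is that of the $(1,0)$-part
of the connection. So the higher cohomology vanishes, and the kernel of
$\bar\partial_x$ on $(k,0)$-forms has constant dimension $r$. Let $\Pi_x$
be the orthogonal projector onto it.

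Translation of $x$ by $\lambda\in\Lambda$ conjugates $\bar\partial_x$ by
the function $e^{2\pi i\lambda\cdot f}$, which is unitary and independent
of $x$. Hence the kernels form a bundle on $T$ with the unitary connection
$\Pi\,d$. Let $E$ be its dual. The index theorem for families gives
$\ch_k(E)=f_*[\Sigma]$ and $\ch_j(E)=0$ for $j>k$.

Differentiating $\bar\partial_x\Pi_x=0$ we get
$(\partial_j\Pi)\Pi=-\bar\partial_x^*\Box^{-1}\alpha_j\Pi$. So the
curvature of $\Pi\,d$ has the components
\begin{equation}\label{curv}
\Pi[\partial_j\Pi,\partial_l\Pi]\Pi
=\Pi\big(\alpha_j^*\Box^{-1}\alpha_l-\alpha_l^*\Box^{-1}\alpha_j\big)\Pi .
\end{equation}
Since $\Box\ge b$ on $(k,1)$-forms, this is $O(1/d)$, which proves (i). In
the situation of (ii) the map $x\mapsto\sum x_j\alpha_j$ is complex
linear, so (\ref{curv}) has type $(1,1)$.

Now let $k=1$ and $\deg L=1$, and let $A$ be the area of $\Sigma$. Then
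$b=2\pi d/A$ and $r=d+O(1)$. Suppose $\bar\partial_xs=0$. Then
$\alpha_js=s'\varpi$, where $s'$ is the contraction of $s$ with a fixed
smooth vector field. Therefore
$$(\Box'\alpha_js,\alpha_js)=\|\bar\partial_xs'\|^2\le c\|s\|^2 .$$
We also have $0\le b^{-1}-\Box^{-1}\le b^{-2}\Box'$. So replacing
$\Box^{-1}$ by $b^{-1}$ changes (\ref{curv}) by $O(d^{-2})$ in operator
norm.

Write $f^*(d\xi_j\wedge d\xi_l)=h_{jl}\varpi$. The operator
$\alpha_j^*\alpha_l-\alpha_l^*\alpha_j$ is multiplication by
$\pm4\pi^2i\,h_{jl}$. Hence, up to transposition,
$$B_{jl}=\pm\frac Ad\,\Pi h_{jl}\Pi+O(d^{-2}).$$
As $f$ is $1$-Lipschitz, $\sum_{j<l}h_{jl}^2\le1$. So
$\sum\Tr(\Pi h_{jl}\Pi)^2\le\sum\Tr(\Pi h_{jl}^2\Pi)\le r$. We conclude
that $r\YM\le A^2+O(1/d)$, which is (iii).

\section{Concluding remarks.}

\subsection{} The starting point of this note is the paper of Beilinson
and Polishchuk \cite{BP}, who recover a curve from its Jacobian by means
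of Mukai's transform \cite{Muk} and ask whether their construction singles
out Jacobians. Corollary \ref{schottky} is a different characterization by
the Fourier transform, and does not answer their question about line
bundles on the theta divisor.

On a Jacobian the bound in \ref{schottky} is attained by classical
objects. The duals of the Picard bundles have $\ch=r+\theta$ and are
stable \cite{EL}, so their Hermite--Einstein connections have $r\YM=g^2$.
By \ref{comp}(ii), for every sequence with $c_1=\theta$ and $r\YM\to g^2$
each limit of $\mu_\nabla$ is the normalized area measure of an
Abel--Jacobi curve.

The solutions of the Schottky problem by the KP equation \cite{Sh}, by
trisecants \cite{Kr} and by $\Gamma_{00}$ \cite{GS} all use the theta
function, as does the hyperelliptic criterion of \cite{MP}, \cite{HJ}.
Buser and Sarnak \cite{BS} found a metric condition, which is necessary
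but not sufficient. Least area in flat tori and its relation to algebraic
cycles were studied by Lawson \cite{La}. The step from $M(\theta)=g$ to
Jacobians is classical; the new step is Theorem \ref{energy}.

\subsection{} The construction in \ref{p0p} is the Nahm transform (see
\cite{BvB}). That covariant derivatives on a torus are matrix coordinates
on the dual torus \cite{T}, and that the commutator action of large
matrices should describe surfaces and their area \cite{Hop}, \cite{IKKT},
are ideas from physics. The bracket of \ref{bracket} is the trace form of
Helton and Howe \cite{HH}, and the cochain in \ref{leib} comes from the
work of Connes \cite{Co} and Quillen \cite{Q}. The signature of $L$ was
used by Berenstein and Dzienkowski \cite{BD} to attach a surface to three
matrices; see also \cite{Lor}. Inequality (\ref{dia}) is a form of the
diamagnetic inequality. Theorems \ref{energy} and \ref{comp} are analogous
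to the convergence of Ginzburg--Landau energies to area \cite{ABO}, with
the rank as the large parameter.

\subsection{} Every class in $H^{2k}(T,\Z)$ is $\ch_k$ of a $k$-admissible
sequence: apply \ref{p0} to real linear maps from a product of elliptic
curves, and take direct sums. So in \ref{hodge}(c) the only restriction is
the condition on $B^{0,2}$. It is a real restriction even for Hodge
classes. By \cite{EGS} the minimal curve class on a very general
principally polarized abelian variety of dimension at least $4$ is not
algebraic. Hence on such a variety $\liminf r\|B^{0,2}\|_2>0$ for every
$1$-admissible sequence with $c_1=\theta$.

Theorem \ref{hodge} is a criterion only, and we deduce no new case of the
Hodge conjecture from it. For $k\ge2$ we also have no sharp analogue of
\ref{energy}. Such an analogue would give a variational form to Debarre's
conjecture \cite{D} on the effectivity of the other minimal classes.

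\end{document}
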